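\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Short-range scattering in quasi-periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H_0=-\Delta+\varepsilon v(\varphi+Ax)$ be a Schr\"odinger operator on $\R^d$ with a real-analytic quasi-periodic potential, and let $|V(x)|\le C\langle x\rangle^{-\rho}$. Trace-class theory provides the wave operators for $H_0$ and $H_0+V$ when $\rho>d$. We prove that they exist and are complete for every $\rho>1$. This holds at high energies for any $\varepsilon$ and almost every frequency matrix $A$, and on the whole spectrum for small $\varepsilon$ and all $A$ outside a set of small measure. Thus Yafaev's problem on the trace-class and smooth theories has a positive answer for these media, in every dimension. The main step is a limiting absorption principle with the weight $\langle x\rangle^{-s}$, $s>1/2$, at almost every energy.
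\end{abstract}
\maketitle

\section{Introduction}

\subsection{Short summary}
Let $v$ be a real-valued real-analytic function on $\mathbb T^\nu=(\R/2\pi\Z)^\nu$, and let $\Omega$ be the cube of $\nu\times d$ matrices with entries in $[-1,1]$. For $A\in\Omega$ and $\varphi\in\mathbb T^\nu$ we consider in $L_2(\R^d)$ the operators
$$
H_0=-\Delta+\varepsilon v(\varphi+Ax),\qquad H_1=H_0+V.
$$
The numbers $d$ and $\nu$ are arbitrary. The potential $V$ is real, measurable and \emph{short-range}:
\begin{equation}\label{sr}
|V(x)|\le C\langle x\rangle^{-\rho}\quad\text{for some }\rho>1,\qquad \langle x\rangle=(1+|x|^2)^{1/2}.
\end{equation}
We write $R_z(H)=(H-z)^{-1}$, $E_j$ for the spectral measure of $H_j$, and $P_j^{(a)}$ for the projection onto its absolutely continuous subspace.

We say that \emph{short-range scattering holds on an interval $I_*$} if for every $\varphi$ and every $V$ satisfying (\ref{sr}) the following is true.

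$\bullet$ For $j=0,1$, $s>1/2$ and a.e. $\lambda\in I_*$, the operator $\langle x\rangle^{-s}R_{\lambda+iy}(H_j)\langle x\rangle^{-s}$ converges in norm as $y\to0^+$.

$\bullet$ The wave operators
$$
W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH_1}e^{-itH_0}E_0(I_*)
$$
exist and map the range of $E_0(I_*)$ isometrically onto the range of $E_1(I_*)P_1^{(a)}$.

\begin{thm}\label{main}
{\rm(a)} Let $\varepsilon\in\R$. For a.e. $A\in\Omega$ there is a number $E_*$ such that short-range scattering holds on $(E_*,\infty)$.

{\rm(b)} For every $\delta>0$ there is $\varepsilon_0>0$ with the following property. If $|\varepsilon|\le\varepsilon_0$, then for all $A\in\Omega$ outside a set of measure less than $\delta$, short-range scattering holds on $\R$.
\end{thm}

The condition $\rho>1$ is optimal, since for $v=0$ and $V=\langle x\rangle^{-1}$ the wave operators do not exist. The theorem says nothing about low energies at large coupling, and it does not exclude singular continuous spectrum for $H_1$.

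\subsection{Introduction}
There are two classical ways to construct wave operators for $H_0=-\Delta+V_0$ and $H_0+V$. The trace-class method works for every bounded $V_0$, but needs $\rho>d$. The smooth method reaches $\rho>1$ \cite{Ag}, but needs the sandwiched resolvent of $H_0$ to be continuous up to the real axis. This is known, for instance, for periodic $V_0$ and for smooth long-range $V_0$. Yafaev \cite[\S2]{Ya2} asked whether $\rho>1$ suffices for every bounded $V_0$. He regarded this as the concrete form of the problem of unifying the two methods, and expected the general answer to be negative.

The unification problem is also raised by Azamov \cite{Az}. He builds stationary scattering theory on the set $\Lambda(H_0;F)$ of energies at which $FR_{\lambda+i0}(H_0)F^*$ exists; see also \cite{Az2}. No regularity in $\lambda$ is needed there, only that this set has full measure. For Hilbert--Schmidt $F$ full measure is a theorem of Birman and Entina \cite{BE}, and this again corresponds to $\rho>d$. Pushnitski and Volberg \cite{PV} gave an abstract condition, in terms of Schatten norms of the sandwiched spectral measure, which covers both methods. To apply any such criterion with $\rho\le d$ one has to control the spectral measure of the background.

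Quasi-periodic media are the natural next case after periodic ones. They have no band functions, and one expects thresholds to be dense. Karpeshina and Shterenberg \cite{KS} for $d=2$, and Karpeshina, Parnovski and Shterenberg \cite{KPS} for all $d\ge2$, proved that for trigonometric polynomials with generic frequencies the absolutely continuous spectrum contains a half-line. They construct eigenfunctions close to plane waves for momenta in a Cantor-type set. Completeness of wave operators requires control of the remaining, resonant, states as well. To our knowledge it has not been established for these operators when $d\ge2$ and $\rho\le d$.

Our proof does not construct eigenfunctions and does not classify resonances. It has three parts.

(1) At a fixed energy, the operator dual to $H_0$ on $\ell_2(\Z^\nu)$ is resonant only for a very small set of momenta (Theorem \ref{LDT}). The scheme here is Bourgain's \cite{Bo2}: chains of resonances are eliminated by semi-algebraic geometry, and Cartan's estimate is used as in \cite{BGS,Bo}. Related estimates were proved in \cite{JLS} and, for duals of continuum operators, in \cite{Sh}. We need general frequency matrices and unbounded energies, so we give a full proof.

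(2) It follows that at distance $y$ from the real axis the resolvent of $H_0$ is described, up to $O(y^\infty)$, by a polynomial family of matrices of size $\log^C(1/y)$. The use of subharmonicity at this point follows Shamis and Sodin \cite{SS}.

(3) The eigenvalues of these matrices replace the band functions. By Yomdin's quantitative Sard theorem \cite{YC}, the energies at which some group velocity is small form a set of small measure. At the other energies we estimate the derivative of the weighted resolvent, losing only small powers of $y$, and then sum over dyadic $y$.

\section{Preliminaries}

\subsection{Notation}
The Lebesgue measure of a set $X$ is $|X|$. Points $m\in\Z^\nu$ are row vectors, called \emph{sites}, so that $mA\in\R^d$. We write $|m|$ for the maximum norm, $Q_N=\{m:|m|\le N\}$, and $\Pi_N$ for the projection onto $\ell_2(Q_N)$. An indicator function and multiplication by it are both denoted by $1_X$. The letters $C,c$ stand for positive constants. When $C$ is an exponent, it depends only on the dimensions involved.

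\subsection{Semi-algebraic sets}
A subset of $\R^n$ has \emph{complexity $B$} ($B\ge2$) if it is a Boolean combination of sign conditions on at most $B$ real polynomials of degree at most $B$. The complexity of a function is that of its graph. We use the following facts, with the number of variables fixed \cite[Chapters 5, 7, 14]{BPR}.

(S1) A set defined from sets of complexity $B$ by a first-order formula of fixed length has complexity $B^C$.

(S2) A family of $s$ polynomials of degree at most $B$ in $q$ variables realizes at most $(CsB)^q$ sign patterns.

(S3) A semi-algebraic function is $C^1$ outside a null set. The domain of a function of one variable of complexity $B$ splits into at most $B^C$ points and intervals on which the function is $C^1$ and monotone.

By (S1), derivatives and distance functions have complexity $B^C$. Also, a set with bounded fibres has a section of complexity $B^C$: choose the coordinates one at a time, taking the midpoint of the leftmost component. By (S3) and Fubini's theorem, a function $f$ of complexity $B$ on a set $X$ satisfies
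\begin{equation}\label{var}
\int_X|\nabla f|\le B^C\sup_X|f|,\qquad\text{if }X\subset\R\text{ or }X\subset[-1,1]^n .
\end{equation}

The first lemma is a simple case of the quantitative Sard theorem \cite{YC}.

\begin{lemma}\label{sard}
Let $f$ have complexity $B$ on $[-\Theta,\Theta]^d$. The values of $f$ at interior points where it is differentiable and $|\nabla f|\le\eta$ form at most $B^C$ intervals or points, of total length at most $B^C\Theta\eta$.
\end{lemma}
\begin{proof}
For each such value $t$ select such a point $\theta(t)$ with $f(\theta(t))=t$. For all but finitely many $t$ the chain rule gives $1\le\eta|\theta'(t)|$. Integrate and use (\ref{var}).
\end{proof}

The next two lemmas are versions of Bourgain's elimination lemmas \cite{Bo2}, \cite[Chapter 9]{Bo}. The first is proved by the double sampling argument of \cite{VC}.

\begin{lemma}\label{vc}
Let $X\subset\R^q\times[-B,B]^d$ have complexity $B$, and let $|X_p|\le\eta$ for every fibre $X_p$, $p\in\R^q$. Then the set of tuples $(\tau_1,\dots,\tau_{q+1})$ lying in a common fibre has measure at most $B^C\eta$.
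\end{lemma}
\begin{proof}
We may assume $0<\eta\le1/2$. Let $n=\lfloor1/(2\eta)\rfloor$, and draw $n+q+1$ independent uniform points from the cube. Let $P$ be the probability that the first $q+1$ of them lie in a common fibre. Given these points and such a fibre, with probability at least $1/2$ the fibre contains none of the other points. So each set of $q+1$ indices is cut out exactly by some fibre with probability at least $P/2$. By (S2), at most $(CnB^2)^q$ sets of indices are cut out. Hence $\frac P2\binom{n+q+1}{q+1}\le(CnB^2)^q$, and $P\le B^C\eta$.
\end{proof}

\begin{lemma}\label{elim}
Let $S\subset\Omega\times[-B,B]^d$ have complexity $B$, and suppose that no fibre $S_A$ contains a ball of radius $r<1/2$. Then for $2\le K\le K'$
$$
\bigl|\{A: mA\in S_A\text{ for some }K\le|m|\le K'\}\bigr|\le B^C\bigl(K^{-1}+K'^\nu r\bigr).
$$
\end{lemma}
\begin{proof}
Let $h(A,\tau)=\min(1,\dist(\tau,\partial S_A))$. This function has complexity $B^C$ and is positive a.e. Where it is differentiable and $0<h<1$, we have $|\nabla_\tau h|=1$.

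(A) Let $\mathcal E$ be the set of $A$ for which there is such a point $(A,\tau)$ with $|\nabla_Ah|>K/2$. Select one, $\tau=\tau(A)$; then $|\tau(A)|\le CB$. By the chain rule, a.e. on $\mathcal E$
$$
K/2\le\bigl|\nabla[h(A,\tau(A))]\bigr|+\|D\tau(A)\|.
$$
So $|\mathcal E|\le B^C/K$ by (\ref{var}).

(B) Fix $m$. By Fubini's theorem there is $\zeta$, $|\zeta|\le r$, such that $h$ is positive and differentiable at $(A,mA+\zeta)$ for a.e. $A$. Put $f(A)=h(A,mA+\zeta)$. Its complexity is $B^C$, whatever $m$ is. If $mA\in S_A$, then $f(A)\le2r<1$. If moreover $A\notin\mathcal E$, then a.e. $|\nabla f(A)|\ge|m|-K/2\ge1$. By (\ref{var}) applied on $\{f\le2r\}$, these $A$ have measure at most $B^Cr$. Now sum over $m$.
\end{proof}

\subsection{Cartan's estimate}
The following lemma is the one-variable estimate \cite[Lecture 11]{Le}, applied on the lines through $\theta_1$ and integrated in polar coordinates.

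\begin{lemma}\label{cartan}
Let $\theta_0,\theta_1\in\R^d$, $|\theta_1-\theta_0|\le\varrho$. Let $f$ be holomorphic in the complex ball $|\theta-\theta_0|<20\varrho$, with $|f|\le e^S$ and $|f(\theta_1)|\ge e^{-S}$, where $S>0$. Then for $t\ge1$
$$
\bigl|\{\theta\in\R^d:|\theta-\theta_0|\le\varrho,\ |f(\theta)|<e^{-tS}\}\bigr|\le C\varrho^de^{-ct}.
$$
\end{lemma}

\section{The dual operator}

From now on $\varepsilon$ is included in $v$. Fix $a,b>0$ such that $|\hat v(m)|\le ae^{-b|m|}$, and put $a_1=2+2a\sum_me^{-b|m|/2}$. Let $W$ be convolution with $\hat v$. For $\theta\in\R^d$ define in $\ell_2(\Z^\nu)$ the self-adjoint operator
$$
(L(\theta)u)(m)=|\theta+mA|^2u(m)+(Wu)(m).
$$
Translation by a site $n$ turns $L(\theta)$ into $L(\theta+nA)$. We write $L_N(\theta)$ for the compression of $L(\theta)$ to $\ell_2(Q_N)$.

The parameters are chosen in the following order. First $\beta$ is a large number depending only on $d$ and $\nu$, and
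$$
\gamma=\beta^{-2d-4},\qquad \kappa_N=\exp(-N^\gamma).
$$
Then $k$ is large depending on $d,\nu,a,b$ and on the constant $c_0$ of Subsection \ref{init}. All energies satisfy $|E|\le k^2$, and all scales $N$, $M$ are at least a fixed positive power of $k$.

\begin{defn}
A point $\theta$ is \emph{$N$-regular} for $(E,A)$ if there is $g\in\ell_2(Q_N)$ such that
\begin{equation}\label{reg}
e^{-2N}\|g\|^2+\kappa_N^{-2}\|(L(\theta)-E)g-\delta_0\|^2\le1 .
\end{equation}
The remaining points form the \emph{resonance set} $\mathcal R_N(E,A)$.
\end{defn}

\begin{lemma}\label{basic}
The set of triples $(\theta,E,A)$ with $\theta\in\mathcal R_N(E,A)$ has complexity $N^C$. If $\theta\in\mathcal R_N(E,A)$, then $|\theta|\le C(k+N^\gamma)$.
\end{lemma}
\begin{proof}
The left side of (\ref{reg}) is a quadratic function of $g$ with positive definite leading part. Its coefficients are polynomials of degree at most $4$ in $(\theta,E,A)$. So its minimum is a ratio of polynomials of degree at most $CN^\nu$.

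Let $M=4N^\gamma/b$ and $|\theta|\ge C(k+N^\gamma)$. Then $|\theta+mA|^2-E\ge a_1$ on $Q_M$. In the norm $\sum e^{b|m|/2}|u(m)|$ the operator $W$ has norm at most $a_1/2$. By the Neumann series, $g=(L_M-E)^{-1}\delta_0$ has norm at most $1$ in this sense. Hence $\|(L-E)g-\delta_0\|\le a_1e^{-bM/2}\le\kappa_N/2$, and (\ref{reg}) holds.
\end{proof}

For fixed $(\theta,E,A)$, call a site $n$ \emph{$N$-admissible} if there is $g$ supported in $n+Q_N$ with $\|g\|\le e^N$ and $\|(L(\theta)-E)g-\delta_n\|\le2\kappa_N$. This is so whenever $\theta+nA$ is $N$-regular.

\begin{lemma}\label{glue}
{\rm(i)} There is a function $w\ge0$, depending only on $N$ and $b$, with $\sum_mw(m)e^{|m|/N^2}\le1/2$ and such that for every $N$-admissible site $n$ and every $u$ in the domain of $L$
\begin{equation}\label{local}
|u(n)|\le e^N\sum_{|m|\le N}|((L-E)u)(n+m)|+\sum_mw(m)|u(n+m)|.
\end{equation}
{\rm(ii)} If all sites outside a set $X$ are $N$-admissible, then
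$$
\|(L-E-i1_X)^{-1}\|\le e^{3N}.
$$
\end{lemma}
\begin{proof}
(i) Let $e=(L-E)g-\delta_n$. Then $u(n)=\langle g,(L-E)u\rangle-\langle e,u\rangle$. For $|m|>N^2$ we have $|e(n+m)|=|(Wg)(n+m)|\le e^{-b|m|/2}$. So we may take $w(m)=2\kappa_N$ for $|m|\le N^2$, and $w(m)=e^{-b|m|/2}$ otherwise.

(ii) Let $(L-E\mp i1_X)u=f$. Taking the imaginary part of $\langle u,f\rangle$ gives $\|1_Xu\|^2\le\|u\|\|f\|$. By (\ref{local}) and Young's inequality,
$$
\|u\|\le\|1_Xu\|+CN^\nu e^N\bigl(\|f\|+\|1_Xu\|\bigr)+\tfrac12\|u\|.
$$
Hence $\|u\|\le e^{3N}\|f\|$, both for the operator and for its adjoint.
\end{proof}

\begin{lemma}\label{cut}
Let $(L(\theta)-E)u=\delta_0$ on $Q_M$, and let $\|u\|\le\exp(M^{1/3})$. Suppose that
$$
|u(n)|\le\sum_mw(m)|u(n+m)|\quad\text{for }M/8\le|n|\le7M/8,
$$
where $w\ge0$ and $\sum_mw(m)\exp(|m|M^{-2/5})\le1/2$. Then $\theta$ is $N$-regular for every $N$ with $M\le N$ and $N^\gamma\le M^{1/3}$.
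\end{lemma}
\begin{proof}
Let $t(n)$ be the distance from $n$ to the complement of the shell $M/8\le|n|\le7M/8$. Let $S=\sup_n|u(n)|\exp(t(n)M^{-2/5})$, which is finite. The hypothesis gives $S\le\max(\|u\|,S/2)$, so $S\le\|u\|$. Therefore
$$
|u(n)|\le\|u\|\exp(-M^{3/5}/8)\quad\text{for }M/4\le|n|\le3M/4 .
$$
Put $g=\Pi_{M/2}u$. Then $(L-E)g-\delta_0=[W,\Pi_{M/2}]u$. The values of $u$ outside the last shell enter this commutator only through $\hat v(m)$ with $|m|\ge M/4$. So its norm is at most $\exp(-\sqrt M)\le\kappa_N/2$. Also $\|g\|\le e^N/2$.
\end{proof}

\section{The measure of the resonance set}

For an interval $I\subset[-k^2,k^2]$ and a matrix $A$, consider the property
$$
({\rm P}_N)\qquad\qquad|\mathcal R_N(E,A)|\le\kappa_N\quad\text{for every }E\in I .
$$
We prove it along the scales $N_0=k^{\gamma/2}$, $N_1=k$, $N_{j+1}=N_j^{2/\gamma}$.

\subsection{The first two scales}\label{init}

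\begin{lemma}\label{small}
If $I=[-k^2,k^2]$ and $\|v\|_\infty\le e^{-2k}$, then $({\rm P}_N)$ holds for all $A$ and $N\in\{N_0,N_1\}$.
\end{lemma}
\begin{proof}
If $||\theta|^2-E|\ge2e^{-N}$, then $g=(|\theta|^2-E)^{-1}\delta_0$ satisfies (\ref{reg}). The other $\theta$ have measure at most $Ck^de^{-N/2}\le\kappa_N$.
\end{proof}

Let $\sigma=2d(\nu d+1)$. Denote by $\Omega(c_0)$ the set of $A$ with the following property. Whenever $l\le d$ and $m_1,\dots,m_l\in Q_T$ are linearly independent, the Gram determinant of $m_1A,\dots,m_lA$ is at least $c_0T^{-\sigma}$.

This determinant is a non-zero polynomial in $A$ with integer coefficients and degree at most $2d$. By Remez's inequality it is less than $t$ on a set of measure at most $Ct^{1/(2d)}$. Summing over dyadic $T$ gives $|\Omega\setminus\Omega(c_0)|\le Cc_0^{1/(2d)}$. For $A\in\Omega(c_0)$, large $T$ and such $m_i$,
\begin{equation}\label{dc}
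\Bigl|\sum_ix_im_iA\Bigr|\ge T^{-C}|x|\qquad(x\in\R^l).
\end{equation}

\begin{lemma}\label{high}
If $I=[k^2/8,k^2]$ and $A\in\Omega(c_0)$, then $({\rm P}_N)$ holds for $N\in\{N_0,N_1\}$.
\end{lemma}
\begin{proof}
Put $T_i=N^{\beta^{i-2d-2}}$ for $0\le i\le2d+1$. Thus $T_{i+1}=T_i^\beta$ and $T_{2d+1}\le k^{1/\beta}$. Fix $E\in I$.

(A) Claim: for every $\theta$, one of the shells $T_{2i}<|n|\le T_{2i+1}$, $0\le i\le d$, contains no site with $||\theta+nA|^2-E|<a_1$.

Suppose that the $i$th shell contains such a site $n_i$ for each $i$. Put $\xi=\theta+n_0A$ and $m_i=n_i-n_0$ for $1\le i\le d$. Then $|\xi|\ge k/4$, $T_{2i}/2\le|m_i|\le2T_{2i+1}$, and
\begin{equation}\label{sphere}
\bigl|2\xi\cdot m_iA+|m_iA|^2\bigr|\le2a_1 .
\end{equation}
In particular $|\xi\cdot m_iA|\le CT_{2i+1}^2$. If $m_1,\dots,m_d$ are independent, then (\ref{dc}) gives $|\xi|\le T_{2d+1}^C$. This is impossible for large $\beta$.

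Otherwise let $l\ge2$ be the first index for which $m_l=\sum_{i<l}x_im_i$, and put $T=T_{2l-1}$. By (\ref{dc}), $|x|\le T^C|m_lA|$. By (\ref{sphere}),
$$
|m_lA|^2\le2a_1+CT^2|x|\le2a_1+T^C|m_lA|.
$$
So $|m_lA|$, $|x|$ and $|m_l|$ are all at most $T^C$. This contradicts $|m_l|\ge T^\beta/2$.

(B) Let $M$ be one of the numbers $T_{2i+1}$; then $M^{1/3}\ge N^{2\gamma}$. The matrix $L_M(\theta)$ can have an eigenvalue within distance $1$ of $E$ only if $k/4\le|\theta|\le2k$. In this region every diagonal entry, and hence every ordered eigenvalue, increases at rate at least $1$ along rays from the origin. So
$$
\|(L_M(\theta)-E)^{-1}\|\le\exp(M^{1/3})
$$
for all these $M$, unless $\theta$ lies in a set of measure at most $k^C\exp(-N^{2\gamma})\le\kappa_N$.

(C) For $\theta$ outside this set, let $M$ be the outer radius of the shell from (A), and let $u=(L_M-E)^{-1}\delta_0$. The equation for $u$ shows that Lemma \ref{cut} applies with $w(m)=ae^{-b|m|}/a_1$. So $\theta$ is $N$-regular.
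\end{proof}

\subsection{The inductive step}

\begin{prop}\label{step}
Let $N,N',N''$ be three consecutive scales. For all $A$ outside a set of measure at most $1/N'$, the properties $({\rm P}_N)$ and $({\rm P}_{N'})$ imply $({\rm P}_{N''})$.
\end{prop}
\begin{proof}
Note that $N'\ge k$, $\kappa_{N'}=e^{-N^2}$ and $\kappa_{N''}=e^{-N'^2}$. By Lemma \ref{basic}, the resonance sets at all three scales lie in the ball $|\theta|\le N'^3/2$. Put $T_{-1}=N'$ and $T_{i+1}=T_i^\beta$, so that $T_{2d+3}\le N''$.

(A) Claim: for $A$ outside a set of measure $1/N'$, property $({\rm P}_N)$ implies the following. For all $E\in I$ and $|\theta|\le N'^3/2$, one of the shells
\begin{equation}\label{shell}
T_{2i-2}<|n|\le T_{2i-1},\qquad1\le i\le d+2,
\end{equation}
contains no site with $\theta+nA\in\mathcal R_N(E,A)$.

Let $\mathcal B_{d+2}$ be the set of $(A,\tau_1,\dots,\tau_{d+2})$, with $\tau_i\in[-N'^3,N'^3]^d$, for which there are $\theta\in\R^d$ and $E\in I$ such that all $\theta+\tau_i$ belong to $\mathcal R_N(E,A)$. Put $r=\kappa_N^{1/(2d(d+2))}$. Recursively, let $\mathcal B_{i-1}$ consist of those $(A,\tau_1,\dots,\tau_{i-1})$ whose fibre in $\mathcal B_i$ contains a ball of radius $r$. All these sets have complexity $N^C$.

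If $A\in\mathcal B_0$, then by Fubini's theorem the fibre of $\mathcal B_{d+2}$ over $A$ has measure at least $c\kappa_N^{1/2}$. If $A$ satisfies $({\rm P}_N)$, then by Lemma \ref{vc} with $p=(\theta,E)$ this measure is at most $N'^C\kappa_N$. So $({\rm P}_N)$ implies $A\notin\mathcal B_0$.

Suppose that $A\notin\mathcal B_0$ and that the $i$th shell contains a resonant site $m_i$ for each $i$. Then $(A,m_1A,\dots,m_{d+2}A)\in\mathcal B_{d+2}$. So for some $i$ the pair $(A,m_iA)$ belongs to
\begin{multline*}
S=\{(A,\tau):(A,m_1A,\dots,m_{i-1}A)\notin\mathcal B_{i-1},\\ (A,m_1A,\dots,m_{i-1}A,\tau)\in\mathcal B_i\}.
\end{multline*}
The fibres of $S$ contain no ball of radius $r$. Apply Lemma \ref{elim} with $B=N'^C$ for each $i$ and each choice of $m_1,\dots,m_{i-1}$. The matrices in question have total measure at most
$$
\sum_{i=1}^{d+2}T_{2i-3}^C\bigl(T_{2i-2}^{-1}+T_{2i-1}^\nu r\bigr)\le1/N'.
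$$
Here we used that $\beta$ is large and that $r$ is smaller than any fixed power of $1/N$. The claim is proved.

(B) Fix such an $A$ satisfying $({\rm P}_N)$ and $({\rm P}_{N'})$. Fix $E\in I$ and $\theta_0$ with $|\theta_0|\le N'^3/2$. Let $M$ be the outer radius of the shell (\ref{shell}) given by (A) for $\theta_0$. Then $N'^{\beta^2}\le M\le N''$. Let $X=Q_{M^{1/\beta}}$, let $n_0$ be the number of sites in $X$, and let $O=\Z^\nu\setminus Q_M$. Put $\varrho=e^{-4N}$ and
$$
G(\theta)=(L(\theta)-E-i1_O)^{-1},\qquad\widetilde G(\theta)=(L(\theta)-E-i1_O-i1_X)^{-1}.
$$
By Lemma \ref{glue}, $\|\widetilde G(\theta_0)\|\le e^{3N}$. The equation for $\widetilde G(\theta_0)$ then shows that $|\theta_0+nA|^2\widetilde G(\theta_0)$ has norm at most $Ck^2e^{3N}$. So for complex $\theta$ with $|\theta-\theta_0|<20\varrho$,
$$
\|(L(\theta)-L(\theta_0))\widetilde G(\theta_0)\|\le Ck^2e^{3N}\varrho\le1/2 .
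$$
Hence $\widetilde G$ is holomorphic in this ball and bounded by $2e^{3N}$. Consider the $n_0\times n_0$ matrix $Y=1+i1_X\widetilde G1_X$. By the resolvent identity, $G$ exists if and only if $Y$ is invertible, and then
\begin{equation}\label{wood}
G=\widetilde G-i\widetilde G1_XY^{-1}1_X\widetilde G,\qquad Y^{-1}=1-i1_XG1_X .
\end{equation}

(C) By $({\rm P}_{N'})$, the real $\theta$ for which some site of $Q_M$ is not $N'$-admissible have measure at most $CM^\nu e^{-N^2}$. This is less than the volume of a ball of radius $\varrho$. So by Lemma \ref{glue} there is a real $\theta_1$ with $|\theta_1-\theta_0|\le\varrho$ and $\|G(\theta_1)\|\le e^{3N'}$.

By (\ref{wood}), Lemma \ref{cartan} applies to $f=\det Y$ with $S=4N'n_0$. Take $t=N'^3$, and use $\|Y^{-1}\|\le\|Y\|^{n_0-1}/|\det Y|$. We find that in the real ball $|\theta-\theta_0|\le\varrho$, outside a set of measure $C\varrho^de^{-cN'^3}$,
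\begin{equation}\label{Gb}
\|G(\theta)\|\le\exp(8N'^4n_0)\le\exp(M^{1/3}).
\end{equation}
The last inequality holds for large $\beta$, since $n_0\le CM^{\nu/\beta}$ and $N'\le M^{1/\beta^2}$.

(D) All sites of $Q_M\setminus X$ remain $N$-admissible throughout this real ball. Indeed, replacing $\theta_0$ by $\theta$ changes $(L-E)g$ by at most $CM\varrho e^N\le\kappa_N$. If (\ref{Gb}) holds, then (\ref{local}) shows that $u=G(\theta)\delta_0$ satisfies the hypotheses of Lemma \ref{cut}. Since $N''^\gamma=N'^2\le M^{1/3}$, the point $\theta$ is $N''$-regular.

Cover the ball $|\theta|\le N'^3/2$ by $C(N'^3/\varrho)^d$ balls of radius $\varrho$ centred in it. We get $|\mathcal R_{N''}(E,A)|\le CN'^{3d}e^{-cN'^3}\le\kappa_{N''}$.
\end{proof}

Since $\sum_{j\ge1}1/N_j\le2/k$, induction gives the following.

\begin{thm}\label{LDT}
Let $k$ be large. For all $A\in\Omega(c_0)$ outside a set of measure at most $2/k$, property $({\rm P}_{N_j})$ holds for all $j$ on $I=[k^2/8,k^2]$. If $\|v\|_\infty\le e^{-2k}$, the same is true on $I=[-k^2,k^2]$.
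\end{thm}

\section{The set $\Lambda(H_0;F)$}

For a bounded operator $F$ put $T_z(H)=FR_z(H)F^*$. Let $\Lambda(H;F)$ be the set of $\lambda$ for which $T_{\lambda+iy}(H)$ converges in norm as $y\to0^+$. This is the first of the two conditions which define the set of the same name in \cite{Az}. Let $F_s=\langle x\rangle^{-s}$.

Throughout this section $A$ and $I$ are such that $({\rm P}_{N_j})$ holds for all $j$, and $I_0$ is a compact interval in the interior of $I$. Constants may depend on these data. We write $R_z=R_z(H_0)$ and $D=-i\nabla$.

Fix $\alpha\in(0,1/4)$. For small $y>0$ let $N=N(y)$ be the least scale $N_j$ with $N_j^\gamma\ge\log^2(1/y)$. Then
$$
N\le\log^C(1/y),\qquad\kappa_N=O(y^\infty).
$$
We also put
$$
\Theta=y^{-\alpha},\qquad\eta=y^{2\alpha},\qquad\mathcal D=[-\Theta,\Theta]^d,\qquad\psi=1_{\mathcal D}.
$$

\subsection{Approximation by finite matrices}
Let
$$
u(\theta,z)=(L(\theta)-z)^{-1}\delta_0,\qquad u^N(\theta,z)=(L_N(\theta)-z)^{-1}\delta_0,
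$$
with components $u_m$ and $u^N_m$. For $y/4\le|\Im z|\le2y$, conjugation by $e^{cy|m|}$ gives the Combes--Thomas bound
\begin{equation}\label{CT}
|u_m(\theta,z)|\le Cy^{-1}e^{-cy|m|}.
\end{equation}

\begin{lemma}\label{approx}
Uniformly for $\dist(\operatorname{Re}z,I_0)\le y$ and $y/4\le|\Im z|\le2y$,
$$
\int_{\mathcal D}\|u(\theta,z)-u^N(\theta,z)\|_{\ell_1}\,d\theta=O(y^\infty).
$$
\end{lemma}
\begin{proof}
We treat $\Im z>0$; the other case is the same. Put $p(\theta,z)=(1-\Pi_N)Wu^N(\theta,z)$. Then $u^N-u=(L-z)^{-1}p$.

(A) For real $E$ let $h=\dist(E,\sigma(L_N(\theta)))$. Always $\|p(\theta,E)\|\le C/h$. If $\theta$ is $N$-regular for $E$, take $g$ from (\ref{reg}) and let $e=(L-E)g-\delta_0$. Then
$$
p(\theta,E)=(1-\Pi_N)e-(1-\Pi_N)W(L_N-E)^{-1}\Pi_Ne,
$$
so that $\|p(\theta,E)\|\le C\kappa_N(1+1/h)$.

(B) Let $\Phi$ be the outer function in the upper half-plane with boundary modulus $1$ on $I$ and $\kappa_N$ off $I$. The harmonic measure of $\R\setminus I$ at $z$ is $O(y)$, so $|\Phi(z)|\ge1/2$. By (A), on the real line
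$$
\|\Phi p\|\le C(1+1/h)(\kappa_N+1_{\rm res}),
$$
where $1_{\rm res}$ is the indicator of the set $\{E\in I,\ \theta\in\mathcal R_N(E,A)\}$.

The subharmonic function $\|\Phi p\|^{1/4}$ is majorized by the Poisson integral of its boundary values. To see this, apply the inequality in the half-planes $\Im z>y_1$, where the function is bounded, and let $y_1\to0$ by dominated convergence. The Poisson kernel $P_z$ satisfies $\int P_z(E)(1+1/h)^{1/2}dE\le CN^\nu y^{-1/2}$. So the Schwarz inequality and $({\rm P}_N)$ give
$$
\int_{\mathcal D}\|p(\theta,z)\|^{1/4}d\theta\le C\Theta^d(N^\nu y^{-1/2})^{1/2}\kappa_N^{1/4}=O(y^\infty).
$$

(C) Since $\|p(\theta,z)\|\le C/y$, it follows that $\int_{\mathcal D}\|u-u^N\|\,d\theta=O(y^\infty)$. On $Q_{y^{-2}}$ the $\ell_1$-norm is at most $Cy^{-\nu}$ times the $\ell_2$-norm. Outside this cube we use (\ref{CT}).
\end{proof}

Let $e_m(x)=e^{im\cdot(\varphi+Ax)}$. We have
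\begin{equation}\label{symbol}
R_z\psi(D)=\sum_me_m\,\bigl(u_m(\cdot,z)\psi\bigr)(D).
\end{equation}
Indeed, the series converges by (\ref{CT}), and applying $H_0-z$ to it term by term gives $\psi(D)$. Define
$$
K_z=\sum_{m\in Q_N}e_m\,\bigl(u^N_m(\cdot,z)\psi\bigr)(D).
$$

For the rest of this section $z=\lambda+iy'$, with $\lambda\in I_0$ and $y/2\le y'\le y$. By Lemma \ref{approx} and Cauchy's formula, the integral kernels of $R_z\psi(D)-K_z$ and of its $z$-derivative are uniformly $O(y^\infty)$. The same is true at $\bar z$.

Since the potential is smooth with bounded derivatives, $E_0((-\infty,k^2+1])$ maps $L_2$ into every Sobolev space. So its product with $1-\psi(D)$ is $O(y^\infty)$. Hence $R_z(1-\psi(D))$ and $R_z^2(1-\psi(D))$ are bounded uniformly in $y$.

Let $\chi_\ell$ be the indicator of the ball $|x|\le\ell$. We conclude that for $\ell\le1/y$
\begin{equation}\label{RK}
\|\chi_\ell(R_z-K_z)\chi_\ell\|+\|\chi_\ell(R_{\bar z}-K_{\bar z})\chi_\ell\|+\|\chi_\ell(R_z^2-\partial_zK_z)\chi_\ell\|\le C .
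\end{equation}

\subsection{The set $Z(y)$ of nearly critical energies}
Let $\lambda_j(\theta)$ be the ordered eigenvalues of $L_N(\theta)$. Then
\begin{equation}\label{poles}
u^N_m(\theta,z)=\sum_j\frac{c_{jm}(\theta)}{\lambda_j(\theta)-z},\qquad|c_{jm}|\le1 .
\end{equation}
Here $c_{jm}$ is the $(m,0)$ entry of the eigenprojection. For a multiple eigenvalue it is assigned to the first index, and the others are set to zero.

The functions $\lambda_j$, $\operatorname{Re}c_{jm}$ and $\Im c_{jm}$ have complexity $N^C$. Indeed, by Descartes' rule the number of eigenvalues above $t$ is determined by the signs of the derivatives of the characteristic polynomial at $t$. The numbers $c_{jm}$ are, up to sign, residues of a rational function given by Cramer's rule, so (S1) applies to them.

Up to a null set, split $\mathcal D$ into sets $\mathcal D_{j0},\dots,\mathcal D_{jd}$ of complexity $N^C$, on which $\lambda_j$ is differentiable and
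$$
\max_l|\partial_l\lambda_j|<\eta\ \text{ on }\mathcal D_{j0},\qquad|\partial_l\lambda_j|\ge\eta\ \text{ on }\mathcal D_{jl}\quad(l\ge1).
$$
By (S3), a line parallel to the $l$th axis meets $\mathcal D_{jl}$ in finitely many points and at most $N^C$ \emph{simple} intervals. By this we mean intervals on which $\lambda_j$, $\partial_l\lambda_j$ and the real and imaginary parts of all $c_{jm}$ are $C^1$ and monotone.

Let $Z(y)$ be the $\eta$-neighbourhood of $\bigcup_j\lambda_j(\mathcal D_{j0})$. By Lemma \ref{sard},
\begin{equation}\label{Z}
Z(y)\text{ is a union of at most }N^C\text{ intervals, and }|Z(y)|\le N^Cy^\alpha .
\end{equation}

\subsection{Two estimates of the resolvent}

\begin{lemma}\label{est1}
If $s>1/2$, $y$ is small and $\lambda\in I_0\setminus Z(y)$, then $\|R_zF_s\|^2\le y^{-1-3\alpha}$.
\end{lemma}
\begin{proof}
The one-dimensional Sobolev embedding in the variable $\theta_l$ gives
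\begin{equation}\label{trace}
\|F_sf(D)F_s\|\le C_s\operatorname*{ess\,sup}\int|f(\theta)|\,d\theta_l,
\end{equation}
where the supremum is over the other variables. By (\ref{poles}),
$$
|u^N_m(\theta,z)-u^N_m(\theta,\bar z)|\le\sum_j\frac{2y'}{(\lambda_j(\theta)-\lambda)^2+y'^2}.
$$
On $\mathcal D_{j0}$ the $j$th term is at most $2y/\eta^2\le2$. Its integral over a simple interval is at most $2\pi/\eta$, by the substitution $t=\lambda_j$. So (\ref{trace}) gives $\|F_s(K_z-K_{\bar z})F_s\|\le N^C/\eta$.

Let $\chi=\chi_{1/y}$. By (\ref{RK}),
$$
y'\|R_z\chi F_s\|^2=\|F_s\chi(\Im R_z)\chi F_s\|\le N^C/\eta .
$$
Finally, $\|R_z(1-\chi)F_s\|\le2y^{s-1}\le2y^{-1/2}$.
\end{proof}

\begin{lemma}\label{est2}
For small $y$ and $1\le\ell\le1/y$,
$$
\int_{I_0\setminus Z(y)}\sup_{y/2\le y'\le y}\|\chi_\ell R_z^2\chi_\ell\|\,d\lambda\le\ell^{d+1}y^{-(d+5)\alpha}.
$$
\end{lemma}
\begin{proof}
With $\xi=x-x'$, the kernel of $\partial_zK_z$ is
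$$
(2\pi)^{-d}\sum_{m,j}e_m(x)\int_{\mathcal D}\frac{c_{jm}(\theta)e^{i\theta\cdot\xi}}{(\lambda_j(\theta)-z)^2}\,d\theta .
$$
For $\lambda\notin Z(y)$, the set $\mathcal D_{j0}$ contributes at most $C\Theta^d\eta^{-2}$ to each integral.

On a simple interval we integrate by parts, using
$$
(\lambda_j-z)^{-2}=-(\partial_l\lambda_j)^{-1}\,\partial_l(\lambda_j-z)^{-1}.
$$
The function $c_{jm}/\partial_l\lambda_j$ has supremum and total variation at most $C/\eta$. So the integral over the interval is bounded by
$$
C(1+|\xi|)\int\frac{d\varsigma(\theta_l)}{|\lambda_j-\lambda|+y}.
$$
Here $\varsigma$ is the sum of $|d(c_{jm}/\partial_l\lambda_j)|$, of $d\theta_l/\eta$, and of masses $1/\eta$ at the end points. It does not depend on $\xi$ or $z$, and its total mass is at most $C\Theta/\eta$. The integral of $(|\lambda_j-\lambda|+y)^{-1}$ over $\lambda\in I_0$ is at most $C\log(1/y)$.

Now integrate over the other $d-1$ variables, and sum over $m,j,l$ and the simple intervals. The kernel of $\partial_zK_z$ is then bounded by $(1+|\xi|)\Psi(\lambda)$, uniformly in $y'$, where
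$$
\int_{I_0\setminus Z(y)}\Psi(\lambda)\,d\lambda\le N^C\Theta^d\eta^{-2}=N^Cy^{-(d+4)\alpha}.
$$
Since $\|\chi_\ell\,\partial_zK_z\,\chi_\ell\|\le C\ell^{d+1}\Psi(\lambda)$, the lemma follows from (\ref{RK}).
\end{proof}

\subsection{The limiting absorption principle}

\begin{thm}\label{LAP}
For every $s>1/2$, almost every point of $I$ belongs to $\Lambda(H_0;F_s)$.
\end{thm}
\begin{proof}
Choose $s'\in(1/2,s)$ and put $\ell=y^{-1/(2d+2)}$. Since $F_s(1-\chi_\ell)\le\ell^{s'-s}F_{s'}$ and $\|F_{s'}R_z\|=\|R_zF_{s'}\|$, Lemma \ref{est1} gives for $\lambda\notin Z(y)$
$$
\|F_sR_z^2F_s\|\le\|\chi_\ell R_z^2\chi_\ell\|+2\ell^{s'-s}y^{-1-3\alpha}.
$$
Choose $\alpha$ so small that $(d+7)\alpha\le1/2$ and $5\alpha\le(s-s')/(2d+2)$. By Lemma \ref{est2}, for small $y$
\begin{equation}\label{key}
\int_{I_0\setminus Z(y)}\sup_{y/2\le y'\le y}\|F_sR_z^2F_s\|\,d\lambda\le y^{-1+\alpha}.
\end{equation}

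Let $y=2^{-n}$. By (\ref{Z}) and the Borel--Cantelli lemma, a.e. $\lambda$ belongs to only finitely many of the sets $Z(2^{-n})$. Multiplying (\ref{key}) by $y$ and summing over $n$, we obtain
$$
\int_0^1\|F_sR_{\lambda+iy}^2F_s\|\,dy<\infty\quad\text{for a.e. }\lambda\in I_0 .
$$
The integrand is the norm of the $y$-derivative of $F_sR_{\lambda+iy}F_s$. So this operator converges in norm as $y\to0^+$.
\end{proof}

\subsection{The initial space of the wave operators}
The next proposition shows that the wave operators are defined on the whole spectral subspace of $H_0$.

\begin{prop}\label{ac}
The spectral measure of $H_0$ has no singular part in the interior of $I$.
\end{prop}
\begin{proof}
Let $\hat f\in C_c^\infty(\R^d)$, and let $\mu$ be the spectral measure of $f$. Such vectors are dense.

(A) Claim: $\mu([E-y,E+y])=O(|\log y|^{-n})$ for every $n$, uniformly in $E\in I_0$.

By (\ref{symbol}) and Lemma \ref{approx}, this measure is at most
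$$
2y|\langle f,R_{E+iy}f\rangle|\le CN^\nu\int_{\operatorname{supp}\hat f}y\|u(\theta,E+iy)\|\,d\theta+O(y^\infty).
$$
Let $N_*$ be the largest scale not exceeding $\frac12\log(1/y)$, so that $N_*\ge(\frac12\log(1/y))^{\gamma/2}$. If $\theta$ is $N_*$-regular, then (\ref{reg}) gives $y\|u\|\le ye^{N_*}+\kappa_{N_*}\le2\kappa_{N_*}$. For the other $\theta$, which have measure at most $\kappa_{N_*}$, we use $y\|u\|\le1$. The claim follows.

(B) Let $Z^+$ be the $\sqrt y$-neighbourhood of $Z(y)\cap I_0$. By (\ref{Z}) it is covered by $N^C$ intervals of radius $y^{\alpha/2}$ centred in $I_0$. So by (A),
$$
y'\int_{Z(y)\cap I_0}\|R_zf\|^2d\lambda\le\pi\mu(Z^+)+C\sqrt y=O(|\log y|^{-2}).
$$
We have $|\langle f,R_z^2f\rangle|\le\|R_zf\|^2$, and $f$ lies in the range of $F_s$. Combining the last estimate with (\ref{key}) and summing over $y=2^{-n}$, we get
$$
\int_0^1\int_{I_0}|\langle f,R_{\lambda+iy}^2f\rangle|\,d\lambda\,dy<\infty .
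$$
Thus the Poisson integral of $\mu$ converges in $L_1(I_0)$. Hence $\mu$ is absolutely continuous in the interior of $I_0$.
\end{proof}

\section{The wave operators}

The passage from boundary values to wave operators belongs to classical stationary theory \cite{Ya}. Our boundary values exist only almost everywhere, and only on a part of the axis, so we include a proof in this form.

\begin{prop}\label{wave}
Let $H_0$ be self-adjoint, and let $H_1=H_0+F^*JF$ with $F$ and $J=J^*$ bounded. Suppose that $T_z(H_0)$ is compact and that a.e. point of a Borel set $Y$ belongs to $\Lambda(H_0;F)$. Then a.e. point of $Y$ belongs to $\Lambda(H_1;F)$, and the limits
$$
\operatorname*{s-lim}_{t\to\pm\infty}e^{itH_1}e^{-itH_0}E_0(Y)P_0^{(a)},\qquad\operatorname*{s-lim}_{t\to\pm\infty}e^{itH_0}e^{-itH_1}E_1(Y)P_1^{(a)}
$$
exist.
\end{prop}
\begin{proof}
(A) Let $P_n$ be finite rank projections increasing to $1$. By compactness, the sets
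$$
Y_n=\{\lambda\in\Lambda(H_0;F):\|J\|\,\|(1-P_n)T_{\lambda+i0}(H_0)\|<1\}
$$
exhaust $\Lambda(H_0;F)$. Put $J'=(1-P_n)J(1-P_n)$ and $H'=H_0+F^*J'F$. The operator $T'=T_z(H')=T_z(H_0)(1+J'T_z(H_0))^{-1}$ converges in norm at every point of $Y_n$.

The operator $K=J-J'$ has finite rank, and the resolvent identity gives
$$
T_z(H_1)=T'-T'KT'+T'\,KT_z(H_1)K\,T'.
$$
Here $KT_z(H_1)K$ is a finite matrix of Cauchy transforms of finite measures, so it has boundary values a.e. This proves the first assertion.

(B) Let $X$ be the set of $\lambda\in Y$ such that $\|\Im T_{\lambda+iy}(H_j)\|\le n$ for all $y>0$ and $j=0,1$. As $n$ grows, these sets exhaust $Y$ up to a null set. By symmetry, it is enough to prove that $e^{itH_1}e^{-itH_0}f$ converges as $t\to+\infty$ for $f=E_0(X)P_0^{(a)}f$.

If an interval $\omega$ contains a point $\lambda\in X$, then
$$
FE_j(\omega)F^*\le2|\omega|\Im T_{\lambda+i|\omega|}(H_j)\le2n|\omega| .
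$$
By Kato's criterion \cite{Ka}, this bound implies
$$
\int\|Fe^{-itH_j}E_j(X)g\|^2dt\le C\|g\|^2 .
$$
Differentiating in $t$ and using the Schwarz inequality, we see that $E_1(X)e^{itH_1}e^{-itH_0}f$ converges. In particular, $\|E_1(X^c)e^{-itH_0}f\|^2$ has a limit, where $X^c=\R\setminus X$. It remains to show that this limit is zero. By Abel summation and Plancherel's theorem it equals
\begin{equation}\label{abel}
\lim_{y\to0^+}\frac y\pi\int\|E_1(X^c)R_{\lambda+iy}(H_0)f\|^2d\lambda .
\end{equation}

(C) The integrand in (\ref{abel}), including the factor $y/\pi$, is majorized by the Poisson integral of the spectral density of $f$. This Poisson integral converges in $L_1$ to a function vanishing off $X$. By Vitali's theorem, it is enough to show that the integrand tends to zero a.e. on $X$.

The function $h_y=FR_{\lambda+iy}(H_0)f$ is the Laplace transform of the square integrable function $iFe^{-itH_0}f$. So it belongs to the vector-valued Hardy class and converges in norm for a.e. $\lambda$. Also,
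$$
R_{\lambda+iy}(H_0)f=R_{\lambda+iy}(H_1)(f+F^*Jh_y).
$$
Consider the seminorm $q_y(g)=\sqrt y\,\|E_1(X^c)R_{\lambda+iy}(H_1)g\|$. For fixed $g$, the quantity $q_y(g)^2/\pi$ is the Poisson integral of a measure which gives no mass to $X$. By Fatou's theorem it tends to zero a.e. on $X$.

Apply this to $g=f$, and to $g=F^*h$ with $h$ in a countable dense set. Since $q_y(F^*h)\le\sqrt n\|h\|$ on $X$ and $h_y$ converges, we obtain $q_y(f+F^*Jh_y)\to0$ a.e. on $X$. The case $t\to-\infty$ is the same, with $\lambda-iy$ in place of $\lambda+iy$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(A) Apply Theorem \ref{LDT} with $k=2^n$. The intervals $(k^2/8,k^2)$ overlap, and the exceptional measures $2/k$ are summable. Almost every $A$ lies in some $\Omega(c_0)$. By the Borel--Cantelli lemma, for a.e. $A$ there is a half-line $I_*=(E_*,\infty)$ covered by the interiors of intervals on which all $({\rm P}_{N_j})$ hold.

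For part (b), choose $a$ and $b$ which serve for all $|\varepsilon|\le1$. Choose $c_0$ with $|\Omega\setminus\Omega(c_0)|<\delta/2$, and then a large $k_1>12/\delta$. Use the first part of Theorem \ref{LDT} for $k=2^nk_1$, $n\ge1$. Use its second part for $k=k_1$, taking $\varepsilon_0\le1$ so small that $\varepsilon_0\|v\|_\infty\le e^{-2k_1}$. Outside a set of matrices of measure less than $\delta$, the interiors of the resulting intervals cover $(-k_1^2,\infty)$. This half-line contains the spectrum of $H_0$, so we may take $I_*=\R$.

None of these choices depends on $\varphi$ or $V$.

(B) By Theorem \ref{LAP}, $\Lambda(H_0;F_s)$ has full measure in $I_*$ for every $s>1/2$. For $1/2<s\le\rho/2$ we have $V=F_sJF_s$ with bounded $J$, and $F_sR_z(H_0)$ is compact. Proposition \ref{wave} gives the limiting absorption principle for $H_1$ with these $s$, and hence with all $s>1/2$.

It also gives the existence of the direct and the inverse wave operators on $I_*$. They are therefore mutually inverse isometries between the ranges of $E_0(I_*)P_0^{(a)}$ and $E_1(I_*)P_1^{(a)}$. By Proposition \ref{ac}, $E_0(I_*)P_0^{(a)}=E_0(I_*)$.
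\end{proof}

\end{document}
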